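\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spn}{span}

\title{The price of simple methods for variational inequalities:\\
memory, conditioning and policy evaluation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Methods for strongly monotone variational inequalities (VIs) that store a few vectors, such as
temporal difference learning and operator extrapolation, have complexity polynomial in the
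condition number $\kappa$. Methods that store an $n\times n$ matrix need only
$\mathrm{poly}(n,\log\kappa)$ operator evaluations. We prove that nearly quadratic memory is
necessary for the latter bound. For each $\gamma\in(0,1)$, every randomized algorithm with
$n^{2-\gamma}$ bits of memory needs $n^{\Omega(\log(\log\kappa/\log n))}$ evaluations, even if each
evaluation has that many correct digits. We then give a method with nearly linear memory that
matches this bound, up to the constant in the exponent, for all operators that are well conditioned
in some unknown inner product norm. This class contains the hard instances. Under Markovian noise
the same method evaluates a policy from a single trajectory in nearly linear memory, and the
conditioning of the features costs only an additive term that is subpolynomial in $\kappa$.
\end{abstract}

\section{Introduction}
We consider the variational inequality (VI)
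\begin{equation}\label{VI}
\text{find } x^*\in X:\qquad \la F(x^*),x-x^*\ra\ge 0\quad\text{for all }x\in X,
\end{equation}
where $X=\R^n$ and $F$ is strongly monotone and Lipschitz continuous. The operator is accessed
either through accurate evaluations or through samples $\tilde F(x,\xi_t)$ driven by a Markov chain.
The main example of the second kind is policy evaluation with linear function approximation.

Kotsalis, Lan and Li \cite{KLL} asked for methods for \eqref{VI} that are both simple and optimal.
Their fast temporal difference (FTD) method stores a constant number of vectors, and its complexity
is polynomial in the condition number $\kappa$. The lower bound that supports this dependence
\cite{Nem} requires a dimension at least as large as the number of iterations. It says nothing when
$\kappa$ is much larger than $n$, as happens when features are nearly collinear. In that regime
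cutting-plane methods need only $\mathrm{poly}(n,\log\kappa)$ evaluations \cite{NOR}, and
least-squares temporal difference learning (LSTD) \cite{BB} is invariant under linear changes of the
features. Both store a matrix. We ask how well a method can do without storing one.

For convex minimization this is an open problem of Woodworth and Srebro \cite{WS}. The lower bounds
in \cite{MSSV,BZJ,CP,MNS} show that small memory costs additional queries, but they are all
polynomial in $n$. Much stronger bounds are known for feasibility problems \cite{Bla,YB}, where the
oracle may return any separating hyperplane. The oracle of \cite{Bla} is discontinuous and changes
over time, and so it can withhold information. A fixed monotone Lipschitz operator has much less
freedom. Indeed, linear systems can be solved in polynomial time and nearly linear space, whatever
their conditioning \cite{LNY}.

In policy evaluation the known methods with linear memory pay polynomially for $\kappa$
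\cite{KLL,LLP}. The recent bounds \cite{KB,LO} that avoid $\kappa$ pay instead for the squared norm
of the solution, which can be of order $\kappa$. For linear regression, a special case, Sharan,
Sidford and Valiant \cite{SSV} conjectured that subquadratic memory forces
$n\cdot\mathrm{poly}(\kappa)$ samples whenever $\kappa$ is polynomially bounded in $n$. Better
bounds are known when the spectrum consists of a few narrow bands \cite{BSLS}.

We study operators that are well conditioned in a norm $\|v\|_\Sigma=(v^\top\Sigma v)^{1/2}$, where
$I\preceq\Sigma\preceq\kappa I$ and $\Sigma$ is unknown. Our contributions are as follows. The main
one is a lower bound (Theorem~\ref{thm:lower}). Every randomized algorithm with $n^{2-\gamma}$ bits of
memory needs
\begin{equation}\label{rate}
n^{\Omega(\log(\log\kappa/\log n))}
\end{equation}
evaluations of $F$. There is no span assumption and no limit on the computation between queries. To
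our knowledge this is the first proof that strongly monotone VIs cannot be solved with
$\mathrm{poly}(n,\log\kappa)$ finite-precision queries in $n^{2-\gamma}$ bits of memory. The hard
operators differ from affine ones by a relative perturbation of $n^{-10}$.

Second, we show that \eqref{rate} is the right order for this class. The recomputed preconditioning
(RP) method stores $O(n\log^2(n\kappa))$ bits and makes $n^{O(\log(\log\kappa/\log n))}$ evaluations
(Corollaries~\ref{cor:exact} and~\ref{cor:tight}). Thus the complexity has the same form for all
memory sizes from nearly linear to $n^{2-\gamma}$, and it drops to a polynomial at quadratic memory.

Third, under Markovian noise RP needs $\exp(O(\sqrt{\log n\,\log(n\kappa)}))$ mixing times of data,
plus a statistical term, when the remaining parameters are polynomial in $n$
(Corollary~\ref{cor:markov}). This gives a policy evaluation method with nearly linear memory whose
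error has the same leading term as that of LSTD (Theorem~\ref{thm:pe}). It also shows that the
conjecture of \cite{SSV} cannot hold with an absolute exponent.

The lower bound uses nested hidden kernels, an idea of Blanchard \cite{Bla} that builds on
\cite{MSSV}, and a union bound over memory states in the manner of \cite{BC}. It has two new
ingredients. One is a random perturbation that preserves monotonicity and hides the deeper kernels at
all length scales. The other is a bound, with exponentially small failure probability, on the number
of kernel vectors that matrix-vector products can produce. The algorithm uses the randomly shifted
rounding of Saks and Zhou \cite{SZ}.

Section~\ref{sec:setup} gives the assumptions. Section~\ref{sec:alg} analyzes the RP method, and
Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:pe} treats policy evaluation, and
Section~\ref{sec:end} lists what remains open.

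\medskip\noindent\textbf{Notation and terminology.}
We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and
Frobenius norms of a matrix. The orthogonal projection onto a subspace $S$ is $\Pi_S$. Logarithms are
natural. The letter $C$ denotes positive constants, which are absolute unless we say otherwise.

\section{Problem statement and assumptions}\label{sec:setup}
We seek the zero $x^*$ of $F:\R^n\to\R^n$.

\medskip\noindent\textit{Assumption A.} We have $|x^*|\le1$, and there is a symmetric matrix $\Sigma$
with $I\preceq\Sigma\preceq\kappa I$ such that, for all $x,y$,
\begin{equation}\label{A}
\la F(x)-F(y),x-y\ra\ge\|x-y\|_\Sigma^2,\qquad \|F(x)-F(y)\|_{\Sigma^{-1}}\le L\|x-y\|_\Sigma .
\end{equation}
The algorithm knows $\kappa$ and $L$, but not $\Sigma$. In the Euclidean norm, $F$ is $1$-strongly
monotone and $L\kappa$-Lipschitz.

We use two oracles. A \emph{$b$-digit oracle} accepts queries with $|x_t|\le2^b$ and returns
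$F(x_t)+e_t$, where the errors are arbitrary subject to $|e_t|\le2^{-b}$. A \emph{Markovian oracle}
returns $\tilde F(x_t,\xi_t)$ and satisfies the following condition with known constants
$\tau\ge1$, $\sigma$ and $\varsigma$.

\medskip\noindent\textit{Assumption B.} For all $t$, all $M\ge1$ and every $x$ determined by the past
$\mathcal F_t$,
\begin{equation}\label{B}
\E\Big[\Big\|\frac1M\sum_{i=1}^M\tilde F(x,\xi_{t+i})-F(x)\Big\|^2_{\Sigma^{-1}}\,\Big|\,\mathcal F_t\Big]
\le\frac{\tau}{M}\big(\sigma^2+\varsigma^2\|x-x^*\|_\Sigma^2\big).
\end{equation}
This holds for bounded noise and a uniformly ergodic chain with mixing time $\tau$. Indeed, if $g$ has
stationary mean zero and $|g|\le1$, then for every initial distribution \cite[Lemma~1]{Bez}
\begin{equation}\label{mix}
\E\big|M^{-1}\textstyle\sum_{i=1}^M g(\xi_i)\big|^2\le C\tau/M .
\end{equation}

An algorithm \emph{with $s$ bits of memory} keeps a state in $\{0,1\}^s$. Its $t$-th query is a function
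of $t$ and the state. The next state is a function of $t$, the state and the answer, and the output is a
function of the last state. These functions are arbitrary measurable maps and may all depend on a common
random string. The lower bound holds in this generality. Our algorithms use only fresh random bits and
count any that they keep.

For a target accuracy $\epsilon\in(0,1]$ we put
\[
\ell=\log\big(4nL\kappa\tau(1+\sigma)(1+\varsigma)/\epsilon\big),\qquad K=2nL(1+\varsigma)\,\ell ,
\]
with $\tau=1$ and $\sigma=\varsigma=0$ for a digit oracle. We will use the following known fact. Faster
versions are given in \cite{LNY}.

\begin{lemma}\label{lem:solve}
Let $W$ be a nonsingular $n\times n$ integer matrix and $v$ an integer vector, both with entries of
$O(\ell)$ bits. Each entry of $W^{-1}v$ can be computed to $O(\ell)$ binary places using $O(n\ell)$ bits
of memory and $(n\ell)^{O(1)}$ reads of entries of $W$.
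\end{lemma}
\begin{proof}
By Cramer's rule it suffices to compute a determinant, which is an integer of $O(n\ell)$ bits. By the
Chinese remainder theorem we can build it up from its residues modulo $O(n\ell)$ primes, each larger than
$n$ and of $O(\ell)$ bits. Modulo such a prime, Newton's identities give the determinant from the traces
of the first $n$ powers of the matrix. Each diagonal entry of a power is obtained by repeated
matrix-vector multiplication, which stores $O(n)$ residues.
\end{proof}

\subsection*{Generalized linear models and regression}
Let $F(x)=\E[\eta f(\eta^\top x)]-\E[\eta f(\eta^\top x^*)]$, where $1\le f'\le L$. Then \eqref{A} holds
with $\Sigma=\E[\eta\eta^\top]$, and $\kappa$ bounds the condition number of the regressors. In noiseless
linear regression with independent Gaussian regressors, $\tilde F(x,\eta)=\eta\eta^\top(x-x^*)$. Here
$L=1$, and \eqref{B} holds with $\tau=1$, $\sigma=0$ and $\varsigma^2=n+1$.

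\section{An algorithm with nearly linear memory}\label{sec:alg}
The method uses a product of preconditioners, each of which reduces the condition number by a fixed
power. No factor is stored. Whenever an entry is needed, it is recomputed from new oracle calls.

\subsection{One preconditioning step}
We first describe the geometry of an operator by its values on a list of points that has a short
description.

\begin{lemma}\label{lem:sketch}
Let $G$ satisfy \eqref{A} with $\Sigma$ replaced by $Q$, where $I\preceq Q\preceq\chi I$ and
$\chi\le\kappa$. From a random seed of $O(n\ell)$ bits one can generate $g_1,\dots,g_p\in[0,1]^n$, with
$p=O(n\ell)$, such that the following holds with probability at least $1-e^{-10\ell}$. The matrix $Z$ with
columns $(G(g_i)-G(0))/\chi$ satisfies
\begin{equation}\label{sketch}
\chi^{-1}\|v\|_Q^2\le K_0|Z^\top v|\,|v|,\qquad |Z^\top v|\le K_0\,\chi^{-1/2}\|v\|_Q
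\qquad\text{for all }v,
\end{equation}
where $256\le K_0=K^{O(1)}$.
\end{lemma}
\begin{proof}
We have $|\la G(g_i)-G(0),v\ra|\le L\sqrt{n\chi}\,\|v\|_Q$. This gives the second inequality and
$\|Z\|\le L\sqrt{np}$.

Let $\Gamma=h\mathbb Z^n\cap[0,1)^n$, where $h=(K\kappa)^{-O(1)}$ is a small power of $4$. Fix
$z\in h\mathbb Z^n$ with $\sum_i|z_i|\le1/2$. At least half of the points $g\in\Gamma$ have $g+z\in\Gamma$,
and for these $\la G(g+z)-G(g),z\ra\ge\|z\|_Q^2$. Each point belongs to at most two such pairs. Hence at
least a quarter of the points $g\in\Gamma$ satisfy $|\la G(g)-G(0),z\ra|\ge\|z\|_Q^2/2$.

Let $g_1,\dots,g_p$ be a random walk on an explicit constant-degree expander with vertex set $\Gamma$ and
normalized second eigenvalue at most $1/8$. The walk is described by $O(\log|\Gamma|+p)$ bits, and it misses
a given set of density $1/4$ with probability at most $(7/8)^{p-1}$ \cite[Theorem~3.6]{HLW}. For a suitable
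$p=O(n\ell)$, a union bound gives $\|z\|_Q^2\le2\chi|Z^\top z|$ for all such $z$ with the stated probability.

Now let $|v|=1/(4\sqrt n)$, and round $v$ toward zero to a vector $z\in h\mathbb Z^n$. Then
\[
\|v\|_Q^2\le2\|z\|_Q^2+2\chi nh^2\le4\chi|Z^\top v|+4\chi Ln\sqrt p\,h+2\chi nh^2 .
\]
By the choice of $h$ the last two terms total at most $|v|^2/2\le\|v\|_Q^2/2$. Thus
$\|v\|_Q^2\le32\sqrt n\,\chi|Z^\top v||v|$, and the first inequality follows by homogeneity.
\end{proof}

\begin{lemma}\label{lem:step}
Suppose that $I\preceq Q\preceq\chi I$ and that \eqref{sketch} holds. Let $(K_0^2/\chi)^{1/6}\le\rho\le1$ and
$\|\hat Z-Z\|\le\rho^3/8$, and put
\begin{equation}\label{P}
P=4\rho I+4\rho^4(\hat Z\hat Z^\top+\rho^4I)^{-1}.
\end{equation}
Then $\|P\|\le8$ and $I\preceq PQP\preceq64K_0\rho^2\chi I$.
\end{lemma}
\begin{proof}
Write $P=4\rho I+4W$. Then $\|W\|\le1$ and $\|\hat Z^\top W\|\le\rho^2/2$, so $\|Z^\top W\|\le\rho^2$. Let
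$|v|=1$. The first inequality in \eqref{sketch} gives $\|Wv\|_Q^2\le K_0\rho^2\chi$. Since also
$\|\rho v\|_Q^2\le\rho^2\chi$, the upper bound follows.

For the lower bound write $v=v_1+v_2$, where $v_1$ belongs to the eigenspaces of $\hat Z\hat Z^\top$ with
eigenvalues at most $\rho^4$ and $v_2$ to the others. If $|v_1|^2\ge1/2$, then
$\|Pv\|_Q\ge|Pv|\ge2|v_1|\ge1$. Otherwise $|\hat Z^\top Pv|\ge4\rho^3|v_2|\ge2\rho^3$, and so
$|Z^\top Pv|\ge\rho^3$. The second inequality in \eqref{sketch} then gives
$\|Pv\|_Q\ge\sqrt\chi\,\rho^3/K_0\ge1$.
\end{proof}

\subsection{Recomputed preconditioning method}
Fix a parameter $\rho_{\min}\in[0,K_0^{-2}]$ and put $\chi_0=\kappa$. While $\chi_j>K_0^{18}$, let $\rho_j$ be
the least power of $2$ that is at least $\max\{\rho_{\min},(K_0^2/\chi_j)^{1/6}\}$, and put
$\chi_{j+1}=64K_0\rho_j^2\chi_j$. Then $\chi_{j+1}\le\max\{\rho_{\min}\chi_j,\chi_j^{5/6}\}$, so the recursion
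stops at an index
\begin{equation}\label{J}
J=O\Big(\log\Big(2+\frac{\log\kappa}{\log K}\Big)+\frac{\log\kappa}{\log(1/\rho_{\min})}\Big),
\qquad J\le\ell .
\end{equation}
Let $h_j$ be the largest power of $2$ that is at most $\rho_j^3/(8np)$. Put $a=300npJ$ and
$R=\lceil\sqrt\kappa+\sigma\rceil$.

\begin{center}\fbox{\parbox{0.94\textwidth}{
\textbf{Algorithm 1. Recomputed preconditioning (RP).}

Set $B_0=I$. For $j=0,\dots,J-1$, draw and store a seed for Lemma~\ref{lem:sketch} and a uniform shift
$\alpha_j\in\{0,1/a,\dots,1-1/a\}$. These define the following matrices, which are not stored:
\begin{itemize}
\item $Z_j$, the matrix of Lemma~\ref{lem:sketch} for $G_j(u)=R^{-1}B_j^\top F(RB_ju)$ and $\chi=\chi_j$;
\item $\hat Z_j=h_j\lfloor Z_j/h_j+\alpha_j\rfloor$, rounded entrywise;
\item $P_j$, given by \eqref{P} with $\hat Z_j$ and $\rho_j$, and $B_{j+1}=B_jP_j$.
\end{itemize}
Starting from $x_0=0$, iterate
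\[
x_{t+1}=x_t-(L\chi_J)^{-2}B_JB_J^\top\hat F(x_t),
\]
where $\hat F(x_t)$ is an oracle answer or the average of a batch of answers.}}
\end{center}

\begin{theorem}\label{thm:upper}
Let Assumption A hold. Algorithm~1 can be implemented with $O(n\ell^2)$ bits of memory so that, with
probability at least $0.9$, it returns $x$ with $\|x-x^*\|_\Sigma^2\le\epsilon$. With a $b$-digit oracle,
$b\ge C\ell$, it makes $K^{O(J+1)}$ queries. Under Assumption B, if $\log(1/\rho_{\min})=O(\ell)$, it uses
\[
\tau\rho_{\min}^{-6}K^{O(J+1)}+K^{O(1)}\tau\sigma^2/\epsilon
\]
samples.
\end{theorem}
\begin{proof}
The operator $G_j$ satisfies \eqref{A} with $Q_j=B_j^\top\Sigma B_j$, and $\|\hat Z_j-Z_j\|\le\rho_j^3/8$. By
Lemmas~\ref{lem:sketch} and~\ref{lem:step} and induction, $I\preceq Q_j\preceq\chi_jI$ for all $j\le J$ with
probability at least $0.99$. The matrix $Z_j$ does not depend on $\alpha_j$. Hence, with probability at least
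$1-3npJ/a=0.99$, no entry of any $Z_j/h_j+\alpha_j$ is within $1/a$ of an integer. We assume both events. Then
\emph{every} estimate of an entry of $Z_j$ with error at most $h_j/a$ yields the same entry of $\hat Z_j$.

\emph{Recursion.} To read an entry in column $i$ of $\hat Z_j$, we compute $x=RB_jg_i$, estimate $F(x)$ and
$F(0)$ by one batch each, apply $B_j^\top/(R\chi_j)$ to the difference, and round. To apply $P_j$ we use
Lemma~\ref{lem:solve} on the integer matrix $h_j^{-2}(\hat Z_j\hat Z_j^\top+\rho_j^4I)$, which takes $K^{O(1)}$
such reads. If $c_j$ batches suffice to apply $B_j$ or $B_j^\top$, then $c_{j+1}\le K^{O(1)}(c_j+1)$. Therefore
$c_J\le K^{O(J)}$. The recursion has depth $J$, and each level holds $O(n\ell)$ bits. Since $\|P_j\|\le8$,
rounding intermediate vectors to $O(\ell)$ binary places contributes less than half of any tolerance in this
proof.

\emph{Iteration.} Write $x_t=B_Ju_t$ and $x^*=B_Ju^*$, so that $|u^*|\le\sqrt\kappa$. The map
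$u\mapsto B_J^\top F(B_Ju)$ is $1$-strongly monotone and $L\chi_J$-Lipschitz. With $\eta=(L\chi_J)^{-2}$, the
exact step therefore contracts by a factor $1-\eta/2$. Suppose that the error in $B_J^\top\hat F(x_t)$ is always
at most
\begin{equation}\label{tol}
\tfrac18\big(|u_t-u^*|+\sqrt{\epsilon/\chi_J}\big).
\end{equation}
Then $|u_t-u^*|\le(1-3\eta/8)^t\sqrt\kappa+\frac13\sqrt{\epsilon/\chi_J}$. As $\chi_J\le K_0^{18}$, we get
$\|x_t-x^*\|_\Sigma^2\le\epsilon$ after $K^{O(1)}$ steps. The whole run uses $K^{O(J+1)}$ batches.

\emph{Batch sizes.} With a digit oracle, a single answer meets all tolerances. Now assume \eqref{B}. We have
$|B_j^\top y|\le\sqrt{\chi_j}\,\|y\|_{\Sigma^{-1}}$, and the points used for $Z_j$ satisfy
$\|x-x^*\|_\Sigma\le3R\sqrt{n\chi_j}$. So batches of size $M$ estimate an entry of $Z_j$ with mean square error
at most $C\tau n(1+\varsigma)^2/M$. The tolerance is $h_j/a\ge\rho_{\min}^3K^{-O(1)}$. By Chebyshev's inequality
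and a union bound, $M=\tau\rho_{\min}^{-6}K^{O(J+1)}$ makes all reads correct with probability $0.99$. In the
same way, batches of size $K^{O(1)}\tau(1+\sigma^2/\epsilon)$ ensure \eqref{tol} at all steps with probability
$0.99$. Finally, by \eqref{B}, all partial sums of batches are at most $e^{O(\ell)}$ in norm with probability
$0.99$, so they fit in memory.
\end{proof}

We now choose $\rho_{\min}$ for each of the two oracles.

\begin{corollary}\label{cor:exact}
With a $b$-digit oracle, $b\ge C\ell$, RP with $\rho_{\min}=0$ makes $K^{O(\log(2+\log\kappa/\log K))}$ queries.
\end{corollary}

\begin{corollary}\label{cor:markov}
Under Assumption B, RP with $\log(1/\rho_{\min})=C\sqrt{\log K\,\log(K\kappa)}$ uses at most
\[
\tau\exp\Big(O\big(\sqrt{\log K\,\log(K\kappa)}\big)\Big)+K^{O(1)}\tau\sigma^2/\epsilon
\]
samples.
\end{corollary}
\begin{proof}[Proof of both corollaries]
Substitute \eqref{J} into Theorem~\ref{thm:upper}. In the first case the second term of \eqref{J} vanishes. In
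the second case $J+1=O(\sqrt{\log(K\kappa)/\log K})$.
\end{proof}

By Corollary~\ref{cor:markov}, noiseless Gaussian regression with $\kappa=n^c$, $c\ge1$, can be solved to
constant accuracy with $O(c^2n\log^2n)$ bits and $n^{O(\sqrt c)}$ samples. For any fixed $c'>0$ this is less than
$n\kappa^{c'}$ once $c$ is large. The exponent in the conjecture of \cite{SSV} must therefore tend to zero as $c$
grows. Note also that if the matrices $\hat Z_j$ are stored and $\rho_{\min}=K_0^{-2}$, then Algorithm~1 uses
$O(n^2\ell^3)$ bits and only $K^{O(1)}\tau(1+\sigma^2/\epsilon)$ queries. We show next that a polynomial bound
requires nearly this much memory.

\section{A lower bound for subquadratic memory}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For each $\gamma\in(0,1)$ there are $c,C>0$ with the following property. Let $n\ge C$ and $n^C\le\kappa\le2^n$,
and put
\[
T_*=n^{c\log(\log\kappa/\log n)} .
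\]
Let $b\le n^2T_*$. Consider a randomized algorithm with $n^{2-\gamma}$ bits of memory. Suppose that, for every $F$
satisfying Assumption A with $L=2$ and every $b$-digit oracle, it returns $\hat x$ with $|\hat x-x^*|\le n^{-4}$
with probability at least $2/3$. Then it makes more than $T_*$ queries in the worst case.
\end{theorem}

The oracle may thus supply more digits than an algorithm with running time $T_*$ can read.

The hard operator contains random matrices $A_1,\dots,A_m$ with rapidly decreasing weights. A random perturbation
hides $A_j$ except along directions close to the kernels of $A_1,\dots,A_{j-1}$. An algorithm can store few such
directions, and it needs many of them to find new directions close to the kernel of $A_j$. Each level therefore
multiplies the number of queries by a power of $n$.

Throughout this section $n$ is large in terms of $\gamma$, $m\le\log n$, and
\[
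s=\lfloor n^{2-\gamma}\rfloor,\quad k=\Big\lfloor\frac n{100m}\Big\rfloor,\quad N=\lfloor n^{1-\gamma/2}\rfloor,\quad
r=\lceil Nn^{-\gamma/30}\rceil,\quad\Lambda=\lfloor n^{\gamma/70}\rfloor,\quad T=\Lambda^m,\quad H=nT .
\]

\subsection{Matrix-vector products give few kernel vectors}
Let $O$ be Haar distributed on $SO(k)$, let $U$ be an independent $k\times n$ matrix with independent
$\mathcal N(0,1/k)$ entries, and put $A=(I-O)U$. A \emph{product query} at $x$ returns $Ax$ and $A^\top Ax$. As in
other matrix-vector lower bounds, such as \cite{BHSW}, we use the fact that the unexplored part of a random matrix
stays random.

\begin{lemma}\label{lem:products}
Let $S$ be the span of at most $N$ adaptive product queries. With probability at least $1-e^{-4s}$, every subspace
of $S$ on which $|Ax|\le|x|/n$ has dimension less than $r$.
\end{lemma}
\begin{proof}
We may assume that the algorithm is deterministic and makes exactly $N$ orthonormal queries $x_t$. After the query
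$x_t$ we reveal
\[
u_t=Ux_t,\quad Ou_t,\quad O^\top u_t,\quad O^2u_t,\quad U^\top y_t,\qquad\text{where } y_t=(I-O^\top)(I-O)u_t .
\]
These determine the answer. Let $V=\spn\{u_t,Ou_t:t\le N\}$ and $D=\lfloor n^{\gamma/20}\rfloor$. Call a subspace
\emph{nearly fixed} if $|Ov-v|\le|v|/(2D)$ on it.

\emph{Step 1. With probability at least $1-e^{-5s}$, nearly fixed subspaces of $V$ have dimension at most $14N/D$.}
Condition on $U$. Then $O$ is examined through $3N$ adaptive products with $O$ or $O^\top$. Let $E$ be the subspace
on which $O$ is currently known, and put $Y=O\Pi_E$. An informative product with $O$ reveals $Ou$ for a unit vector
$u\perp E$, and $Ou$ is uniform on the unit sphere of $(OE)^\perp$. Let $e$ be the projection of $Ou$ onto
$E+OE+\spn\{u\}$. The matrix $Y_1=Y+(Ou-e)u^\top$ is a contraction. Both $Y$ and $u^\top$ annihilate $Ou-e$, so
$\tr Y_1^i=\tr Y^i$ for all $i\ge1$. The updated $Y$ is the contraction $Y_1+eu^\top$. Hence $\tr Y^i$ changes by at
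most $i|e|$. A product with $O^\top$ is treated in the same way, using $Y^\top=O^\top\Pi_{OE}$.

Each $e$ is the projection of a uniform unit vector, in dimension at least $k/2$, onto a subspace of dimension at most
$3N+1$. So the conditional expectation of $\exp(k|e|^2/8)$ is at most $e^{CN}$. It follows that
$\sum|e|^2\le C(N^2+s)/k$ with probability at least $1-e^{-5s}$. On this event the final $Y$ satisfies
\[
|\tr Y^i|\le Ci\sqrt{N(N^2+s)/k}\le iN/D^2 .
\]
Regard $Y$ as a contraction on $E+OE$, which has dimension at most $6N$, and put
\[
\Phi=I+\sum_{i=1}^{D-1}\Big(1-\frac iD\Big)\big(Y^i+(Y^i)^\top\big).
\]
By Sz.-Nagy's dilation theorem, $\Phi$ is a compression of the Fej\'er kernel of a unitary operator. Thus
$\Phi\succeq0$, and $\tr\Phi\le7N$. Since $V\subseteq E$, a unit vector $v$ in a nearly fixed subspace of $V$ has
$|Yv-v|\le1/(2D)$. Then $|Y^iv-v|\le1/2$ for $i<D$, and so $v^\top\Phi v\ge D/2$. The claim follows.

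\emph{Step 2. A representation of $U$ on $S$.}
Condition on $O$ and the past. The component of $u_t$ orthogonal to $y_1,\dots,y_{t-1}$ is a centered Gaussian vector
with covariance $I/k$ on that orthogonal complement. Add an independent Gaussian vector in
$\spn\{y_1,\dots,y_{t-1}\}$ to obtain $g_t\sim\mathcal N(0,I/k)$. The matrix $G=[g_1,\dots,g_N]$ has independent
entries and is independent of $O$. Moreover $u_t-g_t\in(I-O^\top)V$. So there is a linear map $z\mapsto v(z)\in V$ with
\begin{equation}\label{rep}
Ux=Gz+(I-O^\top)v(z)\qquad\text{for }x=\textstyle\sum_tz_tx_t .
\end{equation}

\emph{Step 3. Let $D'=400D^2$ and $\Omega=\sum_{i=0}^{D'-1}(O^\top)^i$. With probability at least $1-e^{-5s}$, there is
a subspace of $\R^N$ of codimension at most $N/D$ on which}
\begin{equation}\label{good}
|Gz|\le3|z|,\qquad|\Omega Gz|\ge(18D-1)|z| .
\end{equation}
We have $\|\Omega\|\le D'$. Since $\E(\tr O^i)^2\le Ci$ for $1\le i\le D'$ \cite{DE}, we also have
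$\|\Omega\|_F^2=(1+o(1))kD'$ with probability $1-o(1)$. For fixed $\Omega$, the least singular value of $\Omega G$ is at
least $(\|\Omega\|_F-C\|\Omega\|\sqrt N)/\sqrt k$ with probability $1-o(1)$ \cite[Chapter~11]{Ver}. So with probability
at least $1/2$ we have $\|G\|\le2$ and $|\Omega Gz|\ge18D|z|$ for all $z$. Call such a pair $(O,G)$ typical.

The law of $(O,G)$ satisfies a logarithmic Sobolev inequality with constant $C/k$ in the Frobenius metric
\cite[Chapter~5]{Mec}. Hence, with probability at least $1-e^{-5s}$, the pair is within distance $C\sqrt{s/k}$ of a
typical pair $(O_0,G_0)$. Then $G-G_0$ and $\Omega G-\Omega_0G_0$ have Frobenius norms at most $CD'^2\sqrt{s/k}$.
Together they have at most $CD'^4s/k\le N/D$ singular values above $1$. This proves \eqref{good}.

\emph{Step 4.} Let $|Ax|\le|x|/n$ on a subspace of $S$. Split this subspace according to whether the singular values of
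$U$ on it exceed $2D/n$. The first part is mapped by $U$ injectively onto a nearly fixed subspace of $V$. On the second
part, $|Ux|\le|z|/D'$. Restrict it to the subspace where \eqref{good} holds. By \eqref{rep}, $v=v(z)$ satisfies
$|Ov-v|\le4|z|$. Multiplying \eqref{rep} by $\Omega$ gives
\[
\Omega Ux=\Omega Gz+\big(I-(O^\top)^{D'}\big)v,
\]
so $2|v|\ge(18D-2)|z|$ and $|v|\ge8D|z|$. Thus $z\mapsto v(z)$ is injective there and has a nearly fixed image. The total
dimension is at most $29N/D<r$.
\end{proof}

\subsection{A random Lipschitz mask}
The next lemma constructs a random Lipschitz function whose values at finitely many points hide every function with a
much smaller Lipschitz constant. Part (ii) adapts the estimate of transportation cost by randomly shifted dyadic grids
\cite{IT}.

\begin{lemma}\label{lem:mask}
Let $0<h_-<h_+$ with $\log(h_+/h_-)\le H^3$. There are a number $H_1=H^{O(1)}$ and a centered Gaussian field $\nu$ on
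$\R^{2n}$, with $\nu(0)=0$, that have the following properties. Let $z_0=0,z_1,\dots,z_t$, with $t\le2T$, be points in
the ball of radius $h_+$, and for $c\in\R^t$ put
\[
\mathcal V(c)=\Var\big(\textstyle\sum_ic_i\nu(z_i)\big)+h_-^2|c|^2 .
\]
\begin{enumerate}
\item[(i)] With probability at least $1-n^{-3}$, $\nu$ is $H_1$-Lipschitz on this ball.
\item[(ii)] If $\varphi_0=0$ and $|\varphi_i-\varphi_{i'}|\le|z_i-z_{i'}|$ for all $i,i'$, then
$|\sum_ic_i\varphi_i|\le H_1\sqrt{\mathcal V(c)}$.
\item[(iii)] Let $z_0'=0,z_1',\dots,z_t'$ satisfy $|(z_i'-z_{i'}')-(z_i-z_{i'})|\le\eta|z_i-z_{i'}|$ for all $i,i'$, where
$\eta\le1/2$, and define $\mathcal V'$ from these points. Then $|\mathcal V'(c)-\mathcal V(c)|\le H_1\eta\,\mathcal V(c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ range over the powers of $2$ in $(h_-/2,32nh_+]$. There are at most $H^4$ of them. Put $\zeta=H^{-6}$. Let
$\psi:\R^{2n}\to[0,1]$ be a product of smooth one-dimensional cutoffs, supported in $[0,1]^{2n}$ and equal to $1$ on
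$[\zeta,1-\zeta]^{2n}$, whose derivatives up to order four are at most $H^{O(1)}$. With independent white noises $W_h$ put
\[
\tilde\nu(z)=\sum_hh\int\psi(z/h-u)\,dW_h(u),\qquad\nu=\tilde\nu-\tilde\nu(0).
\]
The covariance of $\tilde\nu$ is $\sum_hh^2\Psi((z-z')/h)$, where $\Psi(z)=\int\psi(u+z)\psi(u)\,du$. The function $\Psi$ is
supported in $[-1,1]^{2n}$, and its derivatives up to order four are at most $H^{O(1)}$.

(i) In the variable $z/h$, each partial derivative of the term of scale $h$ has variance at most $H^{O(1)}$ and is
$H^{O(1)}$-Lipschitz in $L^2$. By Dudley's entropy bound, its expected supremum on the ball is at most $H^{O(1)}$. Sum over
the scales and coordinates and apply Markov's inequality.

(ii) Put $c_0=-\sum_{i\ge1}c_i$. Shift the nested grids $h\mathbb Z^{2n}$ by a common vector, uniform in a cube of the largest
scale. With probability at least $1/2$, all the $z_i$ lie in one cube of the largest scale, and at every scale $h$ each $z_i$ is
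at distance at least $\zeta h$ from the boundary of its cube. Call such a shift good. For a cube $Q$ of side $h_Q$ put
$c(Q)=\sum_{i:z_i\in Q}c_i$. Then
\[
\Var\Big(\sum_{i\ge1}c_i\nu(z_i)\Big)=\sum_hh^2\int\Big(\sum_{i\ge0}c_i\psi(z_i/h-u)\Big)^2du
\ge\E\Big[\mathbf 1_{\rm good}\sum_Qh_Q^2\,c(Q)^2\Big].
\]
So some good shift has $\sum_Qh_Q^2c(Q)^2\le2\mathcal V(c)$. Choose a representative point in each nonempty cube, taking $z_0$ in
the largest one. Write each $\varphi_i$ as a telescoping sum over the representatives of the cubes that contain $z_i$. This gives
\[
\Big|\sum_ic_i\varphi_i\Big|\le2\sqrt{2n}\sum_Qh_Q|c(Q)|+\sqrt{2n}\,h_-\sum_{i\ge0}|c_i| .
\]
There are at most $(2T+1)H^4$ nonempty cubes, so (ii) follows from the Cauchy--Schwarz inequality.

(iii) By (ii) and Kantorovich--Rubinstein duality, the vector $(c_0,\dots,c_t)$ is a combination
$\sum f_{ii'}(e_i-e_{i'})$ of differences of coordinate vectors with
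$\sum|f_{ii'}|\,|z_i-z_{i'}|\le H^{O(1)}\sqrt{\mathcal V(c)}$. It therefore suffices to show that the covariance of two increments
of $\tilde\nu$ changes by at most $H^{O(1)}\eta$ times the product of their lengths.

Move each $z_i$ to $z_i'$ at constant speed in unit time. At each instant the velocity is a $2\eta$-Lipschitz function of the
position. By Kirszbraun's theorem it extends to a $2\eta$-Lipschitz map $v$ on $\R^{2n}$, which we may take to be smooth by uniform
approximation. The time derivative of the covariance at two moving points is
\[
d(z,z')=\sum_hh\,\la\nabla\Psi((z-z')/h),\,v(z)-v(z')\ra .
\]
Its mixed derivative in $z$ and $z'$ consists of terms $\nabla^2\Psi\cdot\nabla v$ and
$h^{-1}\nabla^3\Psi\cdot(v(z)-v(z'))$. Both are at most $H^{O(1)}\eta$, because $|z-z'|\le\sqrt{2n}\,h$ on the support. Integrating
over the two segments and over time proves the claim.
\end{proof}

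\subsection{The hard operator}
Let $A_j=(I-O_j)U_j$, $j=1,\dots,m$, be independent copies of $A$. For an absolute constant $a_0$ put
\[
\delta_m=H^{-a_0},\qquad\delta_{j-1}=\delta_j^{100},\qquad w_j=\delta_j^{-3},
\]
\[
M_jx=(x,\sqrt{w_1}A_1x,\dots,\sqrt{w_j}A_jx,0)\in\R^{2n},\qquad\Sigma=M_m^\top M_m=I+\sum_{j=1}^mw_jA_j^\top A_j .
\]
We assume that $w_1\le2^n$ and $b\le H^2$. Let $h_-=2^{-b}H^{-2}$ and $h_+=2^bH^2w_1$, and let $\pi$ be the projection onto the ball
of radius $h_+$. Let $\nu_0,\dots,\nu_{m-1}$ be $\R^n$-valued fields whose coordinates are independent copies of the field of
Lemma~\ref{lem:mask}. Define
\begin{equation}\label{F0}
F_0(x)=\Sigma x+\alpha\sum_{j=0}^{m-1}\nu_j(\pi M_jx),\qquad\alpha=\frac1{n^{11}H_1}.
\end{equation}
The $t$-th answer of the oracle is $F_0(x_t)+h_-g_t$, with independent standard Gaussian vectors $g_t$. The exponent in
$H_1=H^{O(1)}$ does not depend on $a_0$, and we take $a_0$ large compared with it.

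Since $\E\|U_j\|_F^2=n$, all $\|A_j\|$ are at most $n$ with probability $1-o(1)$. Since $|M_jv|\le\|v\|_\Sigma$,
Lemma~\ref{lem:mask}(i) shows that with probability $1-o(1)$
\begin{equation}\label{nearly}
|F_0(x)-F_0(y)-\Sigma(x-y)|\le n^{-10}\|x-y\|_\Sigma\qquad\text{for all }x,y .
\end{equation}

The \emph{directions} of a set of queries are the unit vectors $(x-x')/|x-x'|$, where $x\ne x'$ are queries or $0$. A unit vector
$v$ is \emph{$j$-flat} if $|A_iv|\le\delta_i$ for all $1\le i\le j$. For a sequence of queries and a level $j$, we build a subspace
$S$ as follows. Start with $S=\{0\}$. After each query, go through the new $(j-1)$-flat directions in a fixed order, and add to $S$
each one whose distance from the current $S$ exceeds $\delta_j^{20}$. The next proposition says that the answers reveal almost
nothing about $A_j$ beyond its products on $S$.

\begin{proposition}\label{prop:sim}
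Fix $j$, matrices $A_i$ $(i\ne j)$ of norm at most $n$, and a deterministic adaptive strategy with at most $2T$ queries of norm at
most $2^b$. There is a randomized simulator that generates answers, accesses $A_j$ only by product queries at the vectors added to
$S$, and stops if more than $N/2$ of these are needed. For every event $\mathcal E$ that is determined by $A_j$ and the transcript,
and on which $\|A_j\|\le n$ and $\dim S\le N/2$,
\[
\Pr(\mathcal E)\le2\Pr\nolimits_{\rm sim}(\mathcal E)+e^{-4s}.
\]
\end{proposition}
\begin{proof}
Write $A=A_j$ and $\delta=\delta_j$, and consider $S$ after the $t$-th query. Every difference $v$ of two of the points
$0,x_1,\dots,x_t$ satisfies
\begin{equation}\label{key}
\dist(v,S)\le\delta^{20}|M_{j-1}v| .
\end{equation}
If the direction of $v$ is $(j-1)$-flat, this holds by the construction of $S$. Otherwise, for some $i<j$,
$|M_{j-1}v|\ge\sqrt{w_i}\,\delta_i|v|\ge\delta^{-50}|v|$.

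The product queries determine the matrix $A'=A\Pi_S+\Pi_{AS}A(I-\Pi_S)$. On $S$ we have $A'=A$ and $A'^\top A'=A^\top A$. When
$\|A\|\le n$, we have $\|A'\|\le2n$ and
\begin{equation}\label{close}
|(A-A')v|\le n\dist(v,S),\qquad|(A^\top A-A'^\top A')v|\le5n^2\dist(v,S).
\end{equation}
In this case $\pi$ acts as the identity at all points considered below.

Regard the query points as fixed. For $t'\le t$, the first $t'$ answers have a Gaussian law $\mathcal N(\mu,\mathcal C)$, with
randomness coming from the masks and the $g_i$. Let $\mathcal N(\mu',\mathcal C')$ be the law when $A$ is replaced by $A'$. In both
laws the $n$ coordinates are independent. In each coordinate, the quadratic form of $\mathcal C$ dominates $\alpha^2\mathcal V$ for
every mask.

By \eqref{key} and \eqref{close}, each coordinate of $\mu-\mu'$ is a $5n^2w_j\delta^{20}$-Lipschitz function of the points
$M_{j-1}x_i$, and it vanishes at $0$. We apply Lemma~\ref{lem:mask}(ii) to the mask $\nu_{j-1}$. The masks $\nu_i$ with $i<j$ do not
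involve $A$. To those with $i\ge j$ we apply Lemma~\ref{lem:mask}(iii) with $\eta=n\sqrt{w_j}\,\delta^{20}$. Since
$w_j\delta^{20}=\delta^{17}$ and $a_0$ is large, we obtain
\begin{equation}\label{gauss}
|\mathcal C^{-1/2}(\mu-\mu')|\le\delta,\qquad\|\mathcal C^{-1/2}\mathcal C'\mathcal C^{-1/2}-I\|\le\delta .
\end{equation}
The dimension is at most $2H$. So at every $y$ with $|\mathcal C^{-1/2}(y-\mu)|^2\le H^4$, the two log-densities differ by at most
$CH^4\delta\le1/(8T)$.

The simulator draws the $t$-th answer from its conditional law under the current $A'$, given the previous answers. The true
conditional law is the corresponding one under $A$, because each query is a function of the previous answers. Each conditional
density is the quotient of the joint densities for $t'=t$ and $t'=t-1$. Hence the true density of a transcript is at most
$e^{1/2}\le2$ times its simulated density, provided that $|\mathcal C^{-1/2}(y-\mu)|^2\le H^4$ for all prefixes $y$. Under the true
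law this quadratic form is the sum of the squared standardized innovations. It increases with the prefix and ends as a $\chi^2$
variable with at most $2H$ degrees of freedom. As $s\le H^2$, it exceeds $H^4$ with probability at most $e^{-4s}$.
\end{proof}

We now use the bound on memory. A \emph{$j$-block} is the set of queries made at the times $(i-1)\Lambda^j<t\le i\Lambda^j$, for some
$i$. A set of queries is \emph{$j$-thin} if all its $j$-flat directions lie within distance $\delta_j^{1/2}$ of one subspace of
dimension $r$.

\begin{proposition}\label{prop:thin}
Let an algorithm with $s$ bits of memory make $T$ queries. With probability $1-o(1)$, the union of any two $j$-blocks is $j$-thin for
every $j\le m$, and the subspace $S$ of level $m$ for the whole run has dimension at most $N/2$.
\end{proposition}
\begin{proof}
Fix the random string of the algorithm, and work on the event that all $\|A_i\|\le n$. For $j=0$ the claim holds because $r\ge2$.
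Consider two $j$-blocks, possibly equal, and suppose that the union of any two $(j-1)$-blocks inside them is $(j-1)$-thin. Let $S$ be
the subspace of level $j$ built from their queries.

We first show that $\dim S\le N/2$. Each direction involves at most two $(j-1)$-blocks. So all $(j-1)$-flat directions lie within
$\delta_{j-1}^{1/2}=\delta_j^{50}$ of a subspace of dimension $d=4\Lambda^2r$. If $2d$ of them were added to $S$, they would span a
parallelepiped of volume greater than $\delta_j^{40d}$. On the other hand, their matrix has norm at most $\sqrt{2d}$ and has $d$
singular values at most $\sqrt{2d}\,\delta_j^{50}$. The volume is then at most $(2d\,\delta_j^{50})^d$, a contradiction. Hence
$\dim S<8\Lambda^2r\le N/2$.

Suppose that the union of the two blocks is not $j$-thin. The matrix of its $j$-flat directions has at most $9T^2$ columns, and more
than $r$ singular values above $\delta_j^{1/2}$. A unit vector $v$ in the corresponding singular subspace is a combination of the
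columns whose coefficients have absolute sum at most $3T\delta_j^{-1/2}$. Therefore
\[
|A_jv|\le3T\delta_j^{1/2},\qquad\dist(v,S)\le3T\delta_j^{19}.
\]
Projecting onto $S$ gives a subspace of $S$ of dimension greater than $r$ on which $|A_jx|\le|x|/n$.

Now fix the two time intervals and a memory state at the start of each. Running the algorithm on the two intervals from these states
is a deterministic strategy with at most $2T$ queries. If the intervals coincide we run it once. By Proposition~\ref{prop:sim} and
Lemma~\ref{lem:products}, this strategy produces the situation just described with probability at most $3e^{-4s}$. The actual run
agrees with one of these strategies. So the probability that thinness fails for the first time at some level is at most
$3mT^22^{2s}e^{-4s}=o(1)$. The last claim is the bound on $\dim S$ with $j=m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
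Take $m=\lfloor\frac1{10}\log(\log\kappa/\log n)\rfloor$. We have $\log w_1\le3a_0100^m(m+1)\log n$. So if $C$ is large and $c$ is
small, then $1+mn^2w_1\le\kappa$, $T\ge nT_*$ and $b\le H^2$.

Let $q=4r$ and $F_i=\frac43(F_0-\frac12e_i)$ for $i\le q$, where $e_i$ is the $i$-th coordinate vector. With probability $1-o(1)$ the
following hold. We have $\Sigma\preceq\kappa I$. By \eqref{nearly}, each $F_i$ satisfies \eqref{A} with $L=2$, and its zero $x_i^*$ has
$\|x_i^*\|_\Sigma\le1$. Finally, $\frac43h_-|g_t|\le2^{-b}$ for all $t\le T$, so our oracle gives a $b$-digit oracle for each $F_i$.

Suppose that the algorithm makes at most $T_*$ queries. Run it on $F_1,\dots,F_q$ in turn, obtaining $\hat x_1,\dots,\hat x_q$. After
padding, this is one algorithm with $s$ bits of memory and $T$ queries to $F_0$. With probability at least $1/2-o(1)$, at least $q/3$
of the runs succeed.

Let $\Pi$ be the projection onto $\bigcap_j\ker U_j$. Then $\E|(I-\Pi)e_i|^2\le1/100$. With probability at least $3/4$, the matrix
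$(I-\Pi)[e_1,\dots,e_q]$ has squared Frobenius norm at most $q/25$, and so it has at most $q/12$ singular values above $1/\sqrt2$. Thus,
with probability at least $1/5$, there is an $r$-dimensional space of vectors $z\in\R^q$, supported on the successful runs, on which
$|\Pi\sum_iz_ie_i|\ge|z|/\sqrt2$.

Since $\Pi\Sigma=\Pi$, \eqref{nearly} gives $|\Pi x_i^*-\frac12\Pi e_i|\le n^{-10}$. Also $|A_mx_i^*|\le w_m^{-1/2}$. For $z$ in the space
above, $x=\sum_iz_i\hat x_i$ therefore satisfies
\[
|x|\ge|z|/3,\qquad|A_mx|\le\sqrt q\,\big(w_m^{-1/2}+n^{-3}\big)|z|\le|x|/n .
\]
By Proposition~\ref{prop:thin}, with probability at least $1/6$ we have both $\dim S\le N/2$ at level $m$ and an $r$-dimensional subspace
of $\spn\{\hat x_i\}$ on which $|A_mx|\le|x|/n$.

The outputs are functions of the transcript and the random string. Let the simulator of Proposition~\ref{prop:sim}, with $j=m$, make
$q\le N/2$ further product queries at the $\hat x_i$. By Lemma~\ref{lem:products}, the event above has probability at most $3e^{-4s}$.
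This is a contradiction.
\end{proof}

Combining Theorem~\ref{thm:lower} with Corollary~\ref{cor:exact}, we obtain the order of the exponent.

\begin{corollary}\label{cor:tight}
Fix $\gamma\in(0,1)$ and let $C$ be large in terms of $\gamma$. Let $n\ge C$, $n^C\le\kappa\le\exp(n^{(1-\gamma)/3})$, $L=2$ and $b=n^2$. For
every memory size between $Cn\log^2\kappa$ and $n^{2-\gamma}$ bits, the randomized query complexity of finding $x^*$ to accuracy $n^{-4}$ under
Assumption A is
\[
n^{\Theta(\log(\log\kappa/\log n))},
\]
with constants that depend only on $\gamma$.
\end{corollary}

In the stochastic setting a small state-dependent noise can replace the masks, and the operator can then be affine.

\begin{corollary}\label{cor:affine}
The bound of Theorem~\ref{thm:lower} also holds for the number of samples needed for operators $F(x)=\Sigma(x-x^*)$ under Assumptions A and B,
with independent samples, $\tau=1$ and $\sigma,\varsigma\le n^{-9}$. No restriction on the size or precision of the queries is needed.
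\end{corollary}
\begin{proof}
Let $F_0(x)=\Sigma x$ and $F_i=F_0-\frac12e_i$, and let the oracle add the noise $\alpha(1+\|x_t\|_\Sigma^2)^{1/2}g_t$. Assumption B holds because
$\|x_i^*\|_\Sigma\le1$. The matrix $\mathcal C$ is now diagonal, with entries at least $\alpha^2|M_mx_t|^2$. So \eqref{gauss} follows directly from
\eqref{key} and \eqref{close} with $v=x_t$. The rest of the proof is unchanged.
\end{proof}

\section{Policy evaluation in Markov decision processes}\label{sec:pe}
Fix a policy in a finite Markov decision process with discount factor $\beta\in[0,1)$ and rewards $|r_t|\le1$. We observe one trajectory of
transitions $\xi_t=(s_t,a_t,s_{t+1})$, whose mixing time is at most $\tau$. The features $\phi(s)\in\R^n$ satisfy $|\phi(s)|\le1$. Their stationary
second moment matrix is $\Sigma_\phi\succeq\omega I$, so that $\kappa=1/\omega$. In this section $\|\cdot\|$ denotes $\|\cdot\|_{\Sigma_\phi}$, which
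is the root mean square norm of the value function, and $\|\cdot\|_*$ is its dual. The stochastic operator is
\[
\tilde F(\theta,\xi_t)=A(\xi_t)\theta-r_t\phi(s_t),\qquad A(\xi_t)=\phi(s_t)\big(\phi(s_t)-\beta\phi(s_{t+1})\big)^\top .
\]
Let $A$ be the stationary mean of $A(\xi)$, and let $\theta^*$ be the zero of the mean operator.

Let $\lambda$ be a known bound on the leverage $\max_s\|\phi(s)\|_*^2$, and note that $\lambda\ge n$. Unlike $\omega$, the leverage is invariant under
linear changes of the features. It measures the influence of rare states and is not affected by collinearity. The Cauchy--Schwarz inequality and
stationarity give
\begin{equation}\label{pe}
\la Av,v\ra\ge(1-\beta)\|v\|^2,\quad\|Av\|_*\le2\|v\|,\quad\|A(\xi)v\|_*\le2\lambda\|v\|,\quad\|\theta^*\|\le\frac1{1-\beta}.
\end{equation}
We combine two runs of RP with a classical one-step correction.

\begin{theorem}\label{thm:pe}
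Let $M\ge\tau$, and put
\[
\bar K=\frac{2\lambda\log(4M/\omega)}{1-\beta},\qquad\Gamma=\exp\Big(C\sqrt{\log\bar K\,\log(\bar K/\omega)}\Big).
\]
There is an algorithm with $O(n\log^2(\bar KM/\omega))$ bits of memory that reads at most $3M+\tau\Gamma$ transitions and returns $\hat\theta$ such that,
with probability at least $3/4$,
\[
\|\hat\theta-\theta^*+A^{-1}\zeta_M\|\le\bar K^{O(1)}\tau/M .
\]
Here $\zeta_M$ is the average of $\tilde F(\theta^*,\xi_t)$ over a fixed window of $M$ consecutive transitions.
\end{theorem}
\begin{proof}
Consider a stochastic operator $A(\xi)\theta-y(\xi)$ whose mean has a zero of norm at most $\bar K^{O(1)}$. Suppose that its noise at the zero is bounded
in $\|\cdot\|_*$ by a known $\sigma$ with $\sqrt{\tau/M}\le\sigma\le\bar K^{O(1)}$. By \eqref{pe} and \eqref{mix}, after rescaling it satisfies Assumptions A
and B with $\Sigma=\Sigma_\phi/\omega$ and $L,\varsigma\le\bar K^{O(1)}$. By Corollary~\ref{cor:markov}, RP finds the zero with error at most
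$\bar K^{O(1)}\sigma\sqrt{\tau/M}$, with probability $0.9$, from $M+\tau\Gamma/2$ transitions.

A first run, on $\tilde F$, gives $\theta_0$ with $\|\theta_0-\theta^*\|\le\bar K^{O(1)}\sqrt{\tau/M}$. We average $\tilde F(\theta_0,\xi_t)$ over the next $M$
transitions and store the result $y$. By \eqref{mix} and \eqref{pe}, with probability at least $0.95$,
\[
y=A(\theta_0-\theta^*)+\zeta_M+e,\qquad\|e\|_*\le\bar K^{O(1)}\tau/M,\qquad\|\zeta_M\|_*\le\bar K^{O(1)}\sqrt{\tau/M}.
\]
So $\Delta^*=A^{-1}y$ has norm at most $\bar K^{O(1)}\sqrt{\tau/M}$, and the noise of the operator $\Delta\mapsto A(\xi)\Delta-y$ at $\Delta^*$ has a bound of the
same form. A second run gives $\hat\Delta$ with $\|\hat\Delta-\Delta^*\|\le\bar K^{O(1)}\tau/M$. For $\hat\theta=\theta_0-\hat\Delta$ we have
\[
\hat\theta-\theta^*+A^{-1}\zeta_M=-A^{-1}e-(\hat\Delta-\Delta^*),
\]
and the result follows from \eqref{pe}.
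\end{proof}

The term $-A^{-1}\zeta_M$ is the leading term in the error of LSTD on the same window. Suppose, as in \cite{KLL}, that the value function lies in the span of
the features. Then the vectors $\tilde F(\theta^*,\xi_t)$ are martingale differences. If $\E\|\tilde F(\theta^*,\xi_t)\|_*^2\le\sigma_0^2$, then
Theorem~\ref{thm:pe} gives $\|\hat\theta-\theta^*\|^2\le\epsilon$ with probability at least $2/3$ after
\[
O\Big(\frac{\sigma_0^2}{(1-\beta)^2\epsilon}\Big)+\frac{\bar K^{O(1)}\tau}{\sqrt\epsilon}+\tau\Gamma
\]
transitions. The leading term contains neither $\omega$ nor $\tau$. Table~\ref{tab} compares the roles of $\omega$ when the leverage is bounded.

\begin{table}[ht]\centering
\begin{tabular}{|l|c|c|}\hline
Algorithm & Memory, up to logarithms & Dependence of the sample size on $\omega$\\\hline
TD, FTD \cite{KLL}; variance-reduced FTD \cite{LLP} & $n$ & polynomial in $1/\omega$\\\hline
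LSTD \cite{BB} & $n^2$ & none\\\hline
RP (Theorem~\ref{thm:pe}) & $n$ & $(1/\omega)^{o(1)}$ as $\omega\to0$\\\hline
\end{tabular}
\caption{Memory and feature conditioning in policy evaluation.}\label{tab}
\end{table}

\section{Concluding remarks}\label{sec:end}
Strongly monotone VIs cannot be solved with polynomially many finite-precision evaluations in $n^{2-\gamma}$ bits of memory. For operators that are well
conditioned in an unknown inner product norm, the cost of small memory is $n^{\Theta(\log(\log\kappa/\log n))}$, and nearly linear memory attains it. The
constants in the exponents of RP are large, so it settles a question of complexity and is not a practical replacement for temporal difference learning.

Three questions remain open here. Our upper bound does not improve on polynomial dependence for operators that are ill conditioned in every inner product
norm. The operator \eqref{F0} is not a gradient, so Theorem~\ref{thm:lower} does not answer the question of \cite{WS} for convex minimization. Finally, under
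Assumption B there is a gap between Corollaries~\ref{cor:markov} and~\ref{cor:affine}, and the oracle in the latter is not of the rank-one form that arises in
policy evaluation.

\begin{thebibliography}{99}\small
\bibitem{Bez} A. Beznosikov, S. Samsonov, M. Sheshukova, A. Gasnikov, A. Naumov and E. Moulines. First order methods with Markovian noise: from acceleration to variational inequalities. NeurIPS, 2023.
\bibitem{Bla} M. Blanchard. Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems. FOCS, 2024. arXiv:2404.06720.
\bibitem{BZJ} M. Blanchard, J. Zhang and P. Jaillet. Quadratic memory is necessary for optimal query complexity in convex optimization: center-of-mass is Pareto-optimal. COLT, 2023.
\bibitem{BC} A. Borodin and S. Cook. A time-space tradeoff for sorting on a general sequential model of computation. SIAM J. Comput. 11, 1982.
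\bibitem{BB} S. Bradtke and A. Barto. Linear least-squares algorithms for temporal difference learning. Machine Learning 22, 1996.
\bibitem{BHSW} M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. COLT, 2020.
\bibitem{CP} X. Chen and B. Peng. Memory-query tradeoffs for randomized convex optimization. FOCS, 2023.
\bibitem{DE} P. Diaconis and S. Evans. Linear functionals of eigenvalues of random matrices. Trans. Amer. Math. Soc. 353, 2001.
\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. Bull. Amer. Math. Soc. 43, 2006.
\bibitem{IT} P. Indyk and N. Thaper. Fast image retrieval via embeddings. Workshop on Statistical and Computational Theories of Vision, 2003.
\bibitem{BSLS} J. Kelner, A. Marsden, V. Sharan, A. Sidford, G. Valiant and H. Yuan. Big-step-little-step: efficient gradient methods for objectives with multiple scales. COLT, 2022.
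\bibitem{KB} Z. Kobeissi and \'E. Berthier. Fast and robust convergence rate for TD(0) with linear function approximation, universal learning steps and i.i.d.\ samples. arXiv:2606.05967, 2026.
\bibitem{KLL} G. Kotsalis, G. Lan and T. Li. Simple and optimal methods for stochastic variational inequalities, II: Markovian noise and policy evaluation in reinforcement learning. arXiv:2011.08434, 2020.
\bibitem{LO} W.-C. Lee and F. Orabona. A single stepsize suffices for unprojected linear TD(0): simultaneous robust and fast rates via Polyak--Ruppert averaging. arXiv:2606.24981, 2026.
\bibitem{LLP} T. Li, G. Lan and A. Pananjady. Accelerated and instance-optimal policy evaluation with linear function approximation. SIAM J. Math. Data Sci. 5, 2023.
\bibitem{LNY} Y. Liu, H.-A. Nguyen and J. Yang. Numerical linear algebra in linear space. arXiv:2507.02433, 2025.
\bibitem{MSSV} A. Marsden, V. Sharan, A. Sidford and G. Valiant. Efficient convex optimization requires superlinear memory. COLT, 2022.
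\bibitem{Mec} E. Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.
\bibitem{MNS} M. Menart, A. Nikolov and O. Shamir. Stronger memory-query tradeoffs for convex optimization: the limitations of subquadratic memory. arXiv:2607.24827, 2026.
\bibitem{Nem} A. Nemirovski. Information-based complexity of linear operator equations. J. Complexity 8, 1992.
\bibitem{NOR} A. Nemirovski, S. Onn and U. Rothblum. Accuracy certificates for computational problems with convex structure. Math. Oper. Res. 35, 2010.
\bibitem{SZ} M. Saks and S. Zhou. $\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$. J. Comput. System Sci. 58, 1999.
\bibitem{SSV} V. Sharan, A. Sidford and G. Valiant. Memory-sample tradeoffs for linear regression with small error. STOC, 2019. arXiv:1904.08544.
\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
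\bibitem{WS} B. Woodworth and N. Srebro. Open problem: the oracle complexity of convex optimization with limited memory. COLT, 2019.
\bibitem{YB} J. Yu and M. Blanchard. Exponential memory/query-complexity tradeoffs in high-accuracy feasibility problems. arXiv:2611.29320, 2026.
\end{thebibliography}
\end{document}
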